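\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand\bE{\mathbb{E}}
\newcommand\bL{\mathbb{L}}
\newcommand\bT{\mathbb{T}}
\newcommand\bZ{\mathbb{Z}}
\newcommand\fR{\mathbf{R}}
\newcommand\cA{\mathcal{A}}
\newcommand\cF{\mathcal{F}}
\newcommand\cO{\mathcal{O}}
\newcommand\cP{\mathcal{P}}

\begin{document}

\title[Stochastic heat equations with localized controls]
{Failure of null and approximate controllability for stochastic heat equations with localized controls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{60H15, 93B05, 93B07, 35R60}
\keywords{Stochastic heat equation, Null controllability, Approximate controllability, Weighted estimates, Quasi-analytic classes}

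\begin{abstract}
We consider the heat equation with a multiplicative noise $\nu(x)u\,dW_t$ and an adapted control acting on a subdomain. Whether it is null or approximately controllable when $\nu$ depends on $x$ is a long-standing question. We answer it in the negative. There is a nonrandom, time-independent coefficient $\nu$, arbitrarily small and lying in every Gevrey class of order greater than one, for which both properties fail in every time and for every control region that is not dense. Null controllability fails for a generic smooth $\nu$. On the torus we show that the Denjoy--Carleman condition is the exact threshold for approximate controllability, and that analytic coefficients give null controllability.
\end{abstract}

\maketitle

\section{introduction}

The subject of this article is the controlled stochastic heat equation
\begin{equation}\label{main eqn}
du=(\Delta u+1_Gf)\,dt+\nu^k(x)u\,dW^k_t,\qquad t\le T,\quad x\in\cO;\qquad u(0,\cdot)=u_0.
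\end{equation}
Here $\cO$ is either a bounded domain in $\fR^d$, with the zero Dirichlet condition, or the torus $\bT^d=\fR^d/2\pi\bZ^d$, and $G$ is a nonempty open subset of $\cO$. The $W^k$ are finitely or countably many independent Wiener processes, and we sum over $k$. The coefficients $\nu^k$ are nonrandom and do not depend on time. The control $f$ is square integrable and adapted. It may react to the past of the noise but not to its future.

Think of $u$ as the density of a substance which diffuses and has a randomly fluctuating growth rate. One would like to remove the substance, or to bring it close to a prescribed state, by acting only in $G$. Without noise both tasks can be done in any time and from any $G$; see Lebeau and Robbiano \cite{LR} and Fursikov and Imanuvilov \cite{FI}. For \eqref{main eqn} the question goes back to Barbu, R\u{a}\c{s}canu and Tessitore \cite{BRT}. It is known as the problem of null and approximate controllability with one control, and is listed as open by L\"u and Zhang \cite{LZ1,LZ2}.

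We prove that the answer is negative, already for one Wiener process. The simplest example is
$$
d=1,\qquad \nu(x)=\sum_{j\ge1}e^{-j^2}\cos(4^jx),
$$
and there are similar ones in all dimensions. For these coefficients, if $u_0$ does not vanish identically in $\cO\setminus\overline G$, then
\begin{equation}\label{intro bound}
\bE\|u(T)\|^2_{L_2(\cO)}\ge e^{-N(T+1)}\qquad\text{for every $T>0$ and every control $f$},
\end{equation}
where $N$ depends on neither $T$ nor $f$.

Let us recall what is known. Carleman estimates for stochastic heat equations, and null controllability of the backward equation, were obtained in \cite{BRT}. Tang and Zhang \cite{TZ} proved null controllability of general forward equations with a second control, which enters the stochastic term and acts on the whole of $\cO$. The assumptions on the coefficients were relaxed in \cite{Liu}, and semilinear equations were treated in \cite{HLP}, again with the second control. With one control, L\"u \cite{Lu} proved null and approximate controllability when the noise coefficient is independent of $x$; see also \cite{YZ}. We know of no earlier counterexample for coefficients depending on $x$.

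Our results add three things to this picture. First, the theorem of \cite{Lu} does not extend to smooth $x$-dependent coefficients, and null controllability fails for a residual set of them. Second, the additional control of \cite{TZ} cannot be localized, since \eqref{intro bound} remains true when both controls act in $G$. Third, on the torus we find how much regularity restores controllability. Approximate controllability holds throughout a class of coefficients, defined by the decay of Fourier coefficients, exactly when the class is quasi-analytic. Null controllability holds for analytic coefficients.

Our argument has some resemblance to the method used by I.~Kim and K.-H.~Kim \cite{KK} for a different problem, the regularity of quasi-linear equations. Following Krylov \cite{Kr}, they work with norms which are weighted at the boundary and are assembled from pieces whose size depends on the distance to it. They also split the solution into a solution of a stochastic heat equation and a remainder which solves a deterministic equation for each $\omega$ (see also \cite{DDH}). We use a weight, a localization to small pieces and a splitting in a ball $B$ which the control does not touch. The weight makes the values of $u$ on $\partial B$, and hence the control, invisible. The splitting lets us apply a deterministic estimate on each piece.

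More precisely, we put $w=e^{\mu t-\phi}u$ and $\Lambda=(\mu+|\nabla\phi|^2)^{1/2}$, where $\mu$ is large and $\phi$ blows up at $\partial B$. The heat flow amplifies a component of $w$ with frequency $\xi$ at the rate $\Lambda^2-|\xi|^2$. So if $w$ does not grow, it has almost no frequencies below $\Lambda$. Because $w$ is adapted, neither has $\nu w$. For our coefficients these two facts empty a larger band of frequencies, reaching a fixed proportion beyond $\Lambda$. This contradicts the energy identity, by which the mean frequency of $w$ is at most about $\Lambda$. The frequency gap is the new ingredient. To carry out the argument we use Gaussian wave packets as in \cite{CF}, and a mean-square form of the principle behind Norris' lemma \cite{No}, that a small semimartingale has a small martingale part. The positive results combine the Fourier weights of Foias and Temam \cite{FT} with the telescoping argument of \cite{Mi,AEWZ,EMZ}.

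Section 2 contains the statements. Section 3 treats the noise coefficients and the weight. In Section 4 we prove a lower bound for local solutions. The negative results are deduced in Section 5, and the results on the torus are proved in Section 6.

It remains to fix notation. We write $B_r(x)$ for the open ball with center $x$ and radius $r$. The symbol $\|\cdot\|$ denotes the $L_2$ norm in $x$ over the set where the function is defined, and $(h_1,h_2)=\int h_1h_2\,dx$, without complex conjugation. By $\widehat h$ we denote the unitary Fourier transform on $\fR^d$, and $P_K$ is the projection given by $\widehat{P_Kh}=1_{|\xi|\le K}\widehat h$. The letter $N$ stands for constants which may change from line to line.

\section{main results}

We work on a complete probability space $(\Omega,\cF,P)$ with a filtration $(\cF_t)_{t\ge0}$ satisfying the usual conditions, relative to which the $W^k$ are independent Wiener processes. With $\cP$ the predictable $\sigma$-field, put
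$$
\bL_2(T)=L_2(\Omega\times(0,T],\cP;L_2(\cO)),
$$
and define $\bL_2(T,l_2)$ similarly for $l_2$-valued functions.

\begin{assumption}[Boundedness]\label{as bd}
The functions $\nu^k:\fR^d\to\fR$ are Borel, periodic if $\cO=\bT^d$, and $K_0:=\sup_x|\nu(x)|_{l_2}<\infty$.
\end{assumption}

This assumption is in force throughout. We allow a second localized control and consider
\begin{equation}\label{two controls}
du=(\Delta u+1_Gf)\,dt+(\nu^ku+1_Gg^k)\,dW^k_t,\qquad u(0,\cdot)=u_0.
\end{equation}
For $u_0\in L_2(\cO)$, $f\in\bL_2(T)$ and $g\in\bL_2(T,l_2)$ there is a unique solution in $L_2(\Omega\times(0,T],\cP;\mathring W^1_2(\cO))$ with continuous $L_2(\cO)$-valued paths; see \cite{KR}. On the torus, $\mathring W^1_2=W^1_2$. If $f$ and $g$ vanish on $(t,t')$, then It\^o's formula gives
\begin{equation}\label{free energy}
\bE\|u(t')\|^2\le e^{K_0^2(t'-t)}\,\bE\|u(t)\|^2 .
\end{equation}

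\begin{definition}
Equation \eqref{main eqn} is \emph{null controllable} at time $T$ if for each $u_0\in L_2(\cO)$ there is $f\in\bL_2(T)$ with $u(T)=0$ (a.s.). It is \emph{approximately controllable} at time $T$ if for each $u_0\in L_2(\cO)$ the set $\{u(T):f\in\bL_2(T)\}$ is dense in $L_2(\Omega,\cF_T;L_2(\cO))$.
\end{definition}

\begin{definition}
A \emph{gauge} is a continuous, concave, nondecreasing function $M$ on $[0,\infty)$ with $M(0)=0$. It is \emph{quasi-analytic} if
$$
\int_1^\infty M(r)r^{-2}\,dr=\infty .
$$
We write $\cA_M$ for the space of real functions $\nu=\sum_{n\in\bZ^d}\nu_ne^{in\cdot x}$ with
$$
|\nu|_M:=\sum_n e^{M(|n|)}|\nu_n|<\infty .
$$
\end{definition}

Every gauge is subadditive, and $M(r)/r$ is nonincreasing. The next assumption refers to a ball $B$. It says that multiplication by $\nu$ moves frequencies downward at a cost which is less than exponential.

\begin{assumption}[Transfer of frequencies in $B$]\label{as tr}
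There exist $\gamma>1$ and a gauge $M$ which is not quasi-analytic with the following property. For each $\varepsilon>0$ there is $K_\varepsilon$ such that
\begin{equation}\label{transfer}
\|P_{\gamma K}h\|^2\le\varepsilon\|h\|^2+e^{M(K)}\Big(\|P_Kh\|^2+\sum_k\|P_K(\nu^kh)\|^2\Big)
\end{equation}
for all $K\ge K_\varepsilon$ and all $h\in L_2(\fR^d)$ vanishing outside $B$.
\end{assumption}

Our negative results all come from the following estimate. On the torus, a ball always has radius less than $\pi$ and is identified with a Euclidean one.

\begin{theorem}\label{main thm}
Let Assumption \ref{as tr} hold in a ball $B\subset\cO\setminus G$, and let $u_0\in L_2(\cO)$ satisfy $\|u_0\|_{L_2(B)}>0$. Then there is $N=N(B,\nu,u_0)$ such that, for all $T>0$, $f\in\bL_2(T)$ and $g\in\bL_2(T,l_2)$, the solution of \eqref{two controls} satisfies
\begin{equation}\label{main est}
\bE\|u(T)\|^2\ge e^{-N(T+1)} .
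\end{equation}
\end{theorem}

In the next two theorems there is a single Wiener process $W$, and $(\cF_t)$ is its augmented filtration. Put $b=4d$, and let $i(j)\in\{1,\dots,d\}$ be congruent to $j$ modulo $d$. We consider the coefficients
\begin{equation}\label{lacunary}
\nu(x)=\bar\nu(x)+\sum_{j\ge j_0}\varepsilon_j\cos\big(b^jx^{i(j)}\big),\qquad \varepsilon_j=e^{-M(b^j)-j^2}.
\end{equation}
Here $j_0\ge1$, $M$ is a gauge which is not quasi-analytic, and $\bar\nu$ is a real trigonometric polynomial. The frequencies of $\bar\nu$ lie in $\bZ^d$ if $\cO=\bT^d$, and are arbitrary otherwise.

The adjoint of \eqref{main eqn} is the backward equation
\begin{equation}\label{backward}
dp=-(\Delta p+\nu q)\,dt+q\,dW_t,\qquad p(T)=p_T\in L_2(\Omega,\cF_T;L_2(\cO)),
\end{equation}
with the same boundary condition. It has a unique adapted solution $(p,q)$, and $p$ is continuous in $t$ with values in $L_2(\Omega;L_2(\cO))$. If $u$ solves \eqref{main eqn} on $[t,t']\subset[0,T]$ with $u(t)\in L_2(\Omega,\cF_t;L_2(\cO))$, then
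\begin{equation}\label{duality}
\bE(u(t'),p(t'))-\bE(u(t),p(t))=\bE\int_t^{t'}(1_Gf,p)\,dr .
\end{equation}
For these facts see \cite{HP,LZ1}.

\begin{theorem}\label{one thm}
Suppose that $\cO\setminus\overline G\ne\emptyset$.

(i) Let $\nu$ be given by \eqref{lacunary}. Then \eqref{main est} holds for every $u_0$ which does not vanish a.e.\ in $\cO\setminus\overline G$. In particular, at no time $T>0$ is \eqref{main eqn} null controllable or approximately controllable.

(ii) For such $\nu$, every $T>0$ and every ball $B$ with $\overline B\subset\cO$, equation \eqref{backward} has a solution with $p_T\neq0$ and $p(t)=0$ outside $B$ for all $t\in[0,T]$.

(iii) There is a residual set of $\nu$ in $C^\infty(\fR^d)$, or in $C^\infty(\bT^d)$ if $\cO=\bT^d$, with the following property. If a solution of \eqref{main eqn} satisfies $u(T)=0$ for some $T$ and $f$, then $u_0=0$ a.e.\ in $\cO\setminus\overline G$.
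\end{theorem}

\begin{theorem}\label{torus thm}
Let $\cO=\bT^d$, $\overline G\ne\bT^d$ and $T>0$.

(i) Let $M$ be a gauge. Equation \eqref{main eqn} is approximately controllable at time $T$ for every $\nu\in\cA_M$ if and only if $M$ is quasi-analytic.

(ii) If $\nu$ is real analytic, then \eqref{main eqn} is null controllable at time $T$.
\end{theorem}

\begin{remark}
(i) Take $M(r)=r/\log^2(e^3+r)$ and $\bar\nu=0$. Then \eqref{lacunary} lies in every Gevrey class of order greater than one, and $|\nu|_M\to0$ as $j_0\to\infty$.

(ii) Theorem \ref{main thm} also covers the usual spatially homogeneous noises. Let $\nu$ consist of the functions $c_n\cos(n\cdot x)$ and $c_n\sin(n\cdot x)$, $n\in\bZ^d$. Suppose that $\sum c_n^2<\infty$ and $|c_n|\ge e^{-M(|n|)}$ for large $|n|$, where $M$ is not quasi-analytic. Power decay is an example. The $L_2$ norm of $\widehat h$ on $B_K(n)$ equals $\|P_K(e^{-in\cdot x}h)\|$. For large $K$, the balls $B_K(n)$ with $K/2\le|n|\le3K$ cover $\{K<|\xi|\le2K\}$. Summing over these $n$ gives \eqref{transfer} with $\gamma=2$ and the gauge $6M(r)+\sqrt r$.

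(iii) Estimate \eqref{main est} rules out mean-square stabilization at an arbitrarily fast exponential rate. Multiplying $u$ by $e^{ct}$, we see that the equation with an additional drift $cu$ is not stabilizable in mean square if the constant $c$ is large.

(iv) Some condition on $u_0$ is needed. If $\nu$ is smooth and $u_0\in C_c^\infty(G)$, then $(1-t/T)u_0\exp(\nu W_t-\nu^2t/2)$ solves \eqref{main eqn} for a suitable $f$.

(v) We do not decide null controllability in the quasi-analytic classes which contain non-analytic functions. Our positive results are proved only on the torus.
\end{remark}

\section{Auxiliary results on the noise and the weight}

\begin{lemma}\label{lac lem}
The function \eqref{lacunary} satisfies Assumption \ref{as tr} in every ball, with $\gamma=1+b^{-d}/(8d)$ and the gauge $2M(r)+\sqrt r$.
\end{lemma}

\begin{proof}
The shell $\{K<|\xi|\le\gamma K\}$ is the union of its $2d$ subsets on which $\pm\xi^i\ge|\xi|/\sqrt d$. Let $S$ be one of them, and let $\mathbf e$ be the corresponding signed coordinate vector. For large $K$, choose $j>j_0$ with $i(j)=i$ and
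$$
b^{-d}\frac K{2\sqrt d}<b^j\le\frac K{2\sqrt d},
$$
and put $n=b^j\mathbf e$. If $\xi\in S$ and $0\le r\le K/\sqrt d$, then
$$
|\xi-r\mathbf e|^2\le|\xi|^2-\frac{r|\xi|}{\sqrt d},\qquad\text{so that}\qquad
|\xi-r\mathbf e|\le\gamma K-\frac r{2\sqrt d}.
$$
Since $(\gamma-1)K<b^j/(4\sqrt d)$ and $b\ge4\sqrt d$, it follows that
\begin{equation}\label{shift}
|\xi-n|\le K-b^{j-1},\qquad|\xi-2n|\le K\qquad\text{for }\xi\in S.
\end{equation}

Write $\nu=\nu_<+\varepsilon_j\cos(n\cdot x)+\nu_>$, where $\nu_>$ is the sum of the terms with index greater than $j$. For large $K$, $\nu_<$ is a trigonometric polynomial whose frequencies have length at most $b^{j-1}$. The sum of the moduli of its coefficients is bounded independently of $j$. Also
$$
\sup|\nu_>|\le\varepsilon_j\sum_{l>j}e^{j^2-l^2}\le e^{-2j}\varepsilon_j .
$$
Evaluating the Fourier transform of $h\cos(n\cdot x)$ at $\xi-n$, we find
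$$
\widehat h(\xi)=-\widehat h(\xi-2n)+\frac2{\varepsilon_j}\Big(\widehat{\nu h}-\widehat{\nu_<h}-\widehat{\nu_>h}\Big)(\xi-n).
$$
By \eqref{shift}, for $\xi\in S$ the term containing $\nu_<$ involves $\widehat h$ only at frequencies of length at most $K$. Therefore
$$
\|\widehat h\|_{L_2(S)}\le N\varepsilon_j^{-1}\big(\|P_Kh\|+\|P_K(\nu h)\|\big)+2e^{-2j}\|h\| .
$$
Here $\varepsilon_j^{-2}\le\exp(2M(K)+2\log^2K)$, and $j\to\infty$ as $K\to\infty$. We square, sum over the sets $S$, and add $\|P_Kh\|^2$.
\end{proof}

For the rest of this section and in Section 4, we fix a ball $B=B_R(0)$ in which Assumption \ref{as tr} holds, and put $\rho(x)=R-|x|$. Adding $\sqrt r$ to the gauge, we may assume that
\begin{equation}\label{sqrt}
M(r)\ge\sqrt r .
\end{equation}

\begin{lemma}\label{weight lem}
There is a nonnegative $\phi\in C^2(B)$ such that $e^{-\phi}$, extended by zero, is Lipschitz on $\fR^d$, and as $\rho(x)\to0$,
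\begin{equation}\label{weight}
|\nabla\phi|\to\infty,\qquad
\frac{M(|\nabla\phi|)}{\rho\,|\nabla\phi|}\to0,\qquad
\frac{M(|\nabla\phi|)}{|\nabla\phi|^2}\,|D^2\phi|\to0 .
\end{equation}
\end{lemma}

\begin{proof}
The function $J(\sigma)=\int_\sigma^\infty M(r)r^{-2}dr$ is continuously differentiable, has a negative derivative, and tends to zero. For small $\rho$ define $\sigma=\sigma(\rho)$ by $J(\sigma)=\rho^2$. Then $\sigma\to\infty$ as $\rho\to0$, and
$$
\frac{M(\sigma)}\sigma\le J(\sigma)=\rho^2,\qquad|\sigma'|=\frac{2\rho\,\sigma^2}{M(\sigma)} .
$$
Let $\phi\ge0$ be a radial $C^2$ function whose radial derivative equals $\sigma(\rho(x))$ near $\partial B$. There the eigenvalues of $D^2\phi$ are $|\sigma'|$ and, if $d>1$, $\sigma/|x|$. This gives \eqref{weight}. Near $\partial B$ we also have $2|\sigma'|/\sigma\le\sigma$, so that $\phi-2\log\sigma$ is nondecreasing in $|x|$. Hence $e^{-\phi}\le N\sigma^{-2}$, and both $e^{-\phi}$ and its gradient tend to zero at $\partial B$.
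\end{proof}

We fix this $\phi$, and choose $\kappa\in(0,1/2)$ and $\delta>0$ with
\begin{equation}\label{kappa}
\gamma^2(1-\kappa)^3=1+3\delta .
\end{equation}
For $\mu\ge1$ and $z\in B$ define
$$
\Lambda_z=\Lambda(z)=\big(\mu+|\nabla\phi(z)|^2\big)^{1/2},\qquad m_z=M(\Lambda_z),
$$
$$
s_z=\frac{16\,m_z}{\kappa^2\Lambda_z^2},\qquad \ell_z=8s_z\Lambda_z,\qquad B^z=B_{\ell_z}(z).
$$
The balls $B^z$ are the pieces on which we localize. On each of them we compare $\phi$ with its linear part, and we put
$$
R_z(x)=\phi(x)-\phi(z)-\nabla\phi(z)\cdot(x-z).
$$
From now on $o(1)$ denotes a quantity which tends to zero as $\mu\to\infty$, uniformly in all other variables. Note that $m_z\ge\Lambda_z^{1/2}\ge\mu^{1/4}$ by \eqref{sqrt}.

\begin{lemma}\label{cell lem}
For large $\mu$ and all $z\in B$ we have $s_z\le1$ and $\overline{B^z}\subset B$. Moreover, for $x\in B^z$,
\begin{equation}\label{slow}
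\Lambda_x=(1+o(1))\Lambda_z,\qquad s_x=(1+o(1))s_z,
\end{equation}
\begin{equation}\label{remainder}
|\nabla R_z(x)|\le o(1)\frac{|x-z|}{s_z},\qquad|R_z(x)|\le o(1)\frac{|x-z|^2}{s_z}\le o(1)\,m_z .
\end{equation}
\end{lemma}

\begin{proof}
The functions $M(r)/r$ and $M(r)/r^2$ are nonincreasing and tend to zero. In a thin layer near $\partial B$ we use $\Lambda\ge|\nabla\phi|$ and \eqref{weight}. On the remaining compact set we use $\Lambda\ge\sqrt\mu$. This gives
$$
s_z=o(1),\qquad\ell_z=o(1)\rho(z),\qquad s_z|D^2\phi(z)|=o(1).
$$
At any point $x$ with $\Lambda_x\le2\Lambda_z$ we have $s_x\ge s_z/4$, and hence
\begin{equation}\label{hessian}
|\nabla\Lambda(x)|\le|D^2\phi(x)|\le o(1)/s_z .
\end{equation}
Along a segment in $B^z$ starting at $z$, and as long as $\Lambda\le2\Lambda_z$, the function $\Lambda$ therefore changes by at most $o(1)\ell_z/s_z=o(1)\Lambda_z$. So it never reaches $2\Lambda_z$. Thus \eqref{hessian} and the first relation in \eqref{slow} hold in all of $B^z$. The second relation follows because $M(r)\le M(cr)\le cM(r)$ for $c\ge1$. Taylor's formula and the identity $\ell_z^2/s_z=1024\kappa^{-2}m_z$ give \eqref{remainder}.
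\end{proof}

Fix $\chi\in C_c^\infty(B_1(0))$ with $0\le\chi\le1$ and $\chi=1$ on $B_{1/2}(0)$. Put
$$
\chi_z(x)=\chi\Big(\frac{x-z}{\ell_z}\Big),\qquad
\zeta_z(x)=(2\pi s_z)^{-d/4}\chi_z(x)\exp\Big(-\frac{|x-z|^2}{4s_z}+R_z(x)\Big).
$$

\begin{lemma}\label{partition lem}
If $h\in W^1_2(B)$ and $\Lambda h\in L_2(B)$, then
\begin{align}
\int_B\Lambda_z^2\|\zeta_zh\|^2\,dz&=(1+o(1))\|\Lambda h\|^2,\label{part1}\\
\int_B\|\nabla(\zeta_zh)\|^2\,dz&\le(1+o(1))\|\nabla h\|^2+o(1)\|\Lambda h\|^2.\label{part2}
\end{align}
\end{lemma}

\begin{proof}
Fix $x\in B$. For those $z$ with $x\in B^z$, Lemma \ref{cell lem} gives
$$
\zeta_z(x)^2=(1+o(1))(2\pi s_x)^{-d/2}\chi_z(x)^2\exp\Big(-(1+o(1))\frac{|x-z|^2}{2s_x}\Big).
$$
For all other $z$ we have $\zeta_z(x)=0$. If $|z-x|\le\ell_x/4$, then $z\in B^x\subset B$ and $\ell_z=(1+o(1))\ell_x$, so that $\chi_z(x)=1$. Since $\ell_x^2/s_x\to\infty$ uniformly, we obtain
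$$
\int_B\zeta_z(x)^2\,dz=1+o(1).
$$
Together with \eqref{slow} and Fubini's theorem, this proves \eqref{part1}. By \eqref{slow}, \eqref{remainder} and $\ell_z^{-2}\le s_z^{-1}$,
$$
|\nabla\zeta_z(x)|^2\le Ns_x^{-1-d/2}\Big(1+\frac{|x-z|^2}{s_x}\Big)\exp\Big(-\frac{|x-z|^2}{3s_x}\Big).
$$
Hence $\int_B|\nabla\zeta_z(x)|^2dz\le N/s_x=o(1)\Lambda_x^2$. Now \eqref{part2} follows from the product rule and the triangle inequality in $L_2(B\times B)$.
\end{proof}

\section{A lower bound for local solutions}

By a \emph{local solution} on $[0,T+1]$ with initial value $u_0\in L_2(B)$ we mean a function
$$
u\in L_2(\Omega\times(0,T+1],\cP;W^1_2(B))
$$
with continuous $L_2(B)$-valued paths such that, for each $\varphi\in C_c^\infty(B)$,
\begin{equation}\label{local eqn}
(u(t),\varphi)=(u_0,\varphi)+\int_0^t(u,\Delta\varphi)\,dr+\int_0^t(\nu^ku,\varphi)\,dW^k_r
\end{equation}
for all $t\le T+1$ (a.s.). No boundary condition is imposed. For such $u$ we put
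$$
w(t,x)=e^{\mu t-\phi(x)}u(t,x),\qquad I(t)=\int_0^t\bE\|w(r)\|^2\,dr .
$$
In this section, how large $\mu$ must be never depends on $T$, and it depends on $u$ only through $u_0$.

The first lemma is deterministic. It provides an approximate solution of the backward heat equation which is supported in one piece and dies out in a short time.

\begin{lemma}\label{test lem}
Let $\mu$ be large, $z\in B$ and $|\xi|\le(1-\kappa)\Lambda_z$. There is a complex-valued $\Phi\in C_c^\infty([0,1/2]\times B^z)$ such that
$$
\Phi(0,x)=\zeta_z(x)e^{-\phi(x)-i\xi\cdot x},\qquad\Phi(1/2,x)=0,
$$
and for all $\tau\in[0,1/2]$,
\begin{equation}\label{test}
\big\|e^{\phi-\mu\tau}(\partial_\tau+\Delta)\Phi(\tau)\big\|\le e^{-7m_z},\qquad
\big\|e^{\phi}(\mu+\Delta)\Phi(0)\big\|\le e^{m_z}.
\end{equation}
\end{lemma}

\begin{proof}
We drop the index $z$ from $\Lambda,m,s,\ell$. Put
$$
y=x-z,\qquad\eta=\nabla\phi(z),\qquad\theta=\eta+i\xi,\qquad\tau_0=\kappa s\le1/2 .
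$$
For a complex vector $a$, let $a^2$ denote the sum of the squares of its components. For $0\le\tau\le\tau_0$ define
$$
\Psi(\tau,x)=\frac{e^{-\phi(z)-i\xi\cdot z}}{(2\pi s)^{d/4}}\Big(\frac s{s-\tau}\Big)^{d/2}
\exp\Big(-\theta\cdot y-\tau\theta^2-\frac{(y+2\tau\theta)^2}{4(s-\tau)}\Big).
$$
This is a complex Galilean transform of the backward heat kernel, and so $(\partial_\tau+\Delta)\Psi=0$. Moreover $\chi_z\Psi(0)=\zeta_ze^{-\phi-i\xi\cdot x}$. Taking real parts in the exponent, we see that $e^{\phi-\mu\tau}|\Psi|$ equals
$$
(2\pi s)^{-d/4}\Big(\frac s{s-\tau}\Big)^{d/2}
\exp\Big(R_z(x)-\tau\Big(\Lambda^2-\frac{s|\xi|^2}{s-\tau}\Big)-\frac{|y+2\tau\eta|^2}{4(s-\tau)}\Big).
$$
Here $s|\xi|^2/(s-\tau)\le(1-\kappa)\Lambda^2$.

For large $\mu$ we have $s^{-1}\le\Lambda^2$ and $\ell^{-1}\le\Lambda$. Also $|\theta|\le2\Lambda$, and $|y|/s\le8\Lambda$ in $B^z$. Hence $|D^\alpha\Psi|\le N\Lambda^2|\Psi|$ in $B^z$ for spatial derivatives of order $|\alpha|\le2$. By \eqref{sqrt}, every fixed power of $\Lambda$ is at most $e^{o(1)m}$. Using \eqref{remainder}, we conclude that
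\begin{equation}\label{packet}
e^{\phi-\mu\tau}|D^\alpha\Psi|\le\exp\Big(o(1)m-\kappa\tau\Lambda^2-\frac{|y+2\tau\eta|^2}{4s}\Big)
\end{equation}
for $x\in B^z$, $\tau\le\tau_0$ and $|\alpha|\le2$.

Take a smooth function $\vartheta(\tau)$ with $0\le\vartheta\le1$ and $|\vartheta'|\le N/\tau_0$, equal to $1$ for $\tau\le\tau_0/2$ and to $0$ for $\tau\ge\tau_0$. Put $\Phi=\vartheta\chi_z\Psi$. The second bound in \eqref{test} follows from \eqref{packet} and $\mu\le\Lambda^2$. Next,
$$
(\partial_\tau+\Delta)\Phi=\vartheta'\chi_z\Psi+\vartheta\,(2\nabla\chi_z\cdot\nabla\Psi+\Psi\Delta\chi_z).
$$
On the support of the first term,
$$
\kappa\tau\Lambda^2\ge\kappa^2s\Lambda^2/2=8m .
$$
On the support of the second, $|y|\ge4s\Lambda$ and $|2\tau\eta|\le s\Lambda$, so that
$$
\frac{|y+2\tau\eta|^2}{4s}\ge s\Lambda^2\ge8m .
$$
Thus \eqref{packet} gives the first bound in \eqref{test}.
\end{proof}

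The next lemma is where we exploit the fact that $u$ is adapted.

\begin{lemma}\label{low lem}
Let $\mu$ be large, $z\in B$ and $K=(1-\kappa)\Lambda_z$. Then every local solution on $[0,T+1]$ satisfies
$$
\bE\int_0^T\Big(\|P_K(\zeta_zw)\|^2+\sum_k\|P_K(\nu^k\zeta_zw)\|^2\Big)dt\le e^{-5m_z}I(T+1).
$$
\end{lemma}

\begin{proof}
Fix $|\xi|\le K$, take $\Phi$ from Lemma \ref{test lem}, and write $m=m_z$. Put
$$
X_t=\big(\zeta_zw(t),e^{-i\xi\cdot x}\big)=e^{\mu t}(u(t),\Phi(0)),\qquad
X^k_t=\big(\nu^k\zeta_zw(t),e^{-i\xi\cdot x}\big).
$$

{\bf Step 1.} We estimate $X$. Let $t\le T+1/2$. We split $u(t+\tau)$ into $\bar u(\tau)=\bE[u(t+\tau)\,|\,\cF_t]$, which solves the deterministic heat equation in $B$, and a remainder which starts from zero and carries the noise. Only $\bar u$ contributes to $X_t$. Indeed, testing \eqref{local eqn} with the time-dependent function $\Phi$ gives
\begin{align*}
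0=(u(t),\Phi(0))&+\int_0^{1/2}\big(u(t+\tau),(\partial_\tau+\Delta)\Phi(\tau)\big)\,d\tau\\
&+\int_t^{t+1/2}\big(\nu^ku(r),\Phi(r-t)\big)\,dW^k_r .
\end{align*}
The last term is an increment of a square integrable martingale. We condition on $\cF_t$ and multiply by $e^{\mu t}$ to get
$$
X_t=-\bE\Big[\int_0^{1/2}\big(w(t+\tau),e^{\phi-\mu\tau}(\partial_\tau+\Delta)\Phi(\tau)\big)\,d\tau\,\Big|\,\cF_t\Big].
$$
By \eqref{test}, $\bE|X_t|^2\le e^{-14m}\int_t^{t+1/2}\bE\|w\|^2dr$. Hence
\begin{equation}\label{X small}
\int_0^{T+1/2}\bE|X_t|^2\,dt\le e^{-14m}I(T+1).
\end{equation}

{\bf Step 2.} We estimate $X^k$. By \eqref{local eqn} and \eqref{test},
$$
dX_t=Y_t\,dt+X^k_t\,dW^k_t,\qquad Y_t=\big(w(t),e^\phi(\mu+\Delta)\Phi(0)\big),\qquad|Y_t|\le e^m\|w(t)\| .
$$
For $t'\in[T,T+1/2]$, It\^o's formula for $|X|^2$ gives
$$
\sum_k\bE\int_0^T|X^k_t|^2\,dt\le\bE|X_{t'}|^2+2\,\bE\int_0^{T+1/2}|X_t||Y_t|\,dt .
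$$
We average over $t'$ and use \eqref{X small} and the Cauchy--Schwarz inequality. Adding \eqref{X small} to the result, we obtain
$$
\bE\int_0^T\Big(|X_t|^2+\sum_k|X^k_t|^2\Big)dt\le(3e^{-14m}+2e^{-6m})\,I(T+1).
$$
It remains to integrate over the set $\{|\xi|\le K\}$, whose measure is at most $N\Lambda_z^d\le e^{o(1)m}$.
\end{proof}

\begin{theorem}\label{local thm}
Let $u_0\in L_2(B)$ be nonzero. There is $\mu=\mu(B,\nu,u_0)$ such that for every $T>0$ and every local solution on $[0,T+1]$ with initial value $u_0$,
$$
\int_T^{T+1}\bE\|u(t)\|^2_{L_2(B)}\,dt\ge e^{-2\mu(T+1)} .
$$
\end{theorem}

\begin{proof}
Since $e^{-\phi}$ is Lipschitz and vanishes on $\partial B$, we have
$$
w\in L_2(\Omega\times(0,T+1];\mathring W^1_2(B)),\qquad \Lambda w\in L_2(\Omega\times(0,T+1]\times B).
$$
So all integrals below are finite.

{\bf Step 1.} We show that for large $\mu$,
\begin{equation}\label{gap}
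\bE\int_0^T\|\nabla w\|^2dt\ge(1+2\delta)\,\bE\int_0^T\|\Lambda w\|^2dt-I(T+1).
\end{equation}
Let $z\in B$, $h=\zeta_zw(t)$ and $K=(1-\kappa)\Lambda_z$. Since $K\ge\sqrt\mu/2$, we may use \eqref{transfer} with $\varepsilon=\kappa$. By Plancherel's theorem and \eqref{kappa},
\begin{align*}
\|\nabla h\|^2&\ge\gamma^2K^2\big(\|h\|^2-\|P_{\gamma K}h\|^2\big)\\
&\ge(1+3\delta)\Lambda_z^2\|h\|^2-\gamma^2\Lambda_z^2e^{m_z}\Big(\|P_Kh\|^2+\sum_k\|P_K(\nu^kh)\|^2\Big).
\end{align*}
We integrate over $\Omega\times(0,T)$ and over $z\in B$. By Lemma \ref{low lem}, the term which is subtracted contributes at most
$$
\gamma^2I(T+1)\int_B\Lambda_z^2e^{-4m_z}dz=o(1)\,I(T+1).
$$
Lemma \ref{partition lem} now yields
$$
(1+o(1))\,\bE\int_0^T\|\nabla w\|^2dt\ge(1+3\delta-o(1))\,\bE\int_0^T\|\Lambda w\|^2dt-o(1)\,I(T+1),
$$
which implies \eqref{gap}.

{\bf Step 2.} We compare \eqref{gap} with the energy identity. In $W^{-1}_2(B)$ we have
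$$
dw=(\mu w+e^{\mu t-\phi}\Delta u)\,dt+\nu^kw\,dW^k_t .
$$
Furthermore,
$$
-\int_B\nabla u\cdot\nabla(e^{-2\phi}u)\,dx=-\|\nabla(e^{-\phi}u)\|^2+\big\||\nabla\phi|e^{-\phi}u\big\|^2 .
$$
Therefore It\^o's formula for the square of the norm \cite{KR} gives
$$
\bE\|w(T)\|^2+2\,\bE\int_0^T\|\nabla w\|^2dt
=\|w(0)\|^2+\bE\int_0^T\Big(2\|\Lambda w\|^2+\sum_k\|\nu^kw\|^2\Big)dt .
$$
We insert \eqref{gap} and use $\Lambda^2\ge\mu$ and $\phi\ge0$. This leads to
$$
(4\delta\mu-K_0^2)\,I(T)\le\|u_0\|^2+2I(T+1).
$$
In particular, for large $\mu$,
\begin{equation}\label{growth}
6I(T)\le\|u_0\|^2+2I(T+1).
\end{equation}

{\bf Step 3.} We absorb the initial value. Choose $\varphi\in C_c^\infty(B)$ with $(u_0,\varphi)=1$, and put $a(t)=\bE(u(t),\varphi)$. Then $a'(t)=\bE(u(t),\Delta\varphi)$ for almost all $t$. Since $\phi$ is bounded on the support of $\varphi$,
$$
|a(t)|+|a'(t)|\le Ne^{-\mu t}\big(\bE\|w(t)\|^2\big)^{1/2},
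$$
where $N$ depends only on $\phi$ and $\varphi$. Hence
$$
1=a(0)=\int_0^1\big(a(t)-(1-t)a'(t)\big)dt\le N\mu^{-1/2}I(1)^{1/2}.
$$
We finally fix $\mu$ so large that this implies $I(1)\ge\|u_0\|^2+2$. Then \eqref{growth} gives $2I(T)\le I(T+1)$. Consequently,
$$
e^{2\mu(T+1)}\int_T^{T+1}\bE\|u(t)\|^2dt\ge I(T+1)-I(T)\ge\tfrac12I(T+1)\ge\tfrac12I(1)\ge1,
$$
as claimed.
\end{proof}

\section{Proof of Theorems \ref{main thm} and \ref{one thm}}

\begin{proof}[Proof of Theorem \ref{main thm}]
Extend $f$ and $g$ by zero to $(T,T+1]$, and solve \eqref{two controls} on $[0,T+1]$. Since $B\cap G=\emptyset$, the restriction of $u$ to $B$ is a local solution. By Theorem \ref{local thm} and \eqref{free energy},
$$
e^{-2\mu(T+1)}\le\int_T^{T+1}\bE\|u(t)\|^2_{L_2(\cO)}dt\le e^{K_0^2}\,\bE\|u(T)\|^2_{L_2(\cO)} .
$$
This gives \eqref{main est} with $N=2\mu+K_0^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{one thm}]
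(i) Choose a ball $B\subset\cO\setminus\overline G$ with $\|u_0\|_{L_2(B)}>0$, and apply Lemma \ref{lac lem} and Theorem \ref{main thm}. By \eqref{main est}, zero is not in the closure of the set of states reachable from $u_0$ at time $T$.

(ii) Apply (i) with $G=\cO\setminus\overline B$. The states reachable from any $u_0$ form a translate of the linear space of states reachable from $0$. Hence this linear space is not dense. Let $p_T\neq0$ be orthogonal to it. By \eqref{duality}, $\bE\int_0^T(1_Gf,p)dt=0$ for all $f\in\bL_2(T)$. Thus $p(t)=0$ in $G$ for almost all $t$, and by continuity for all $t$.

(iii) Let $\{\varphi_l\}$ be a countable dense subset of $L_2(\cO\setminus\overline G)$, and extend each $\varphi_l$ by zero. For an integer $n\ge1$, let $S_{\nu,n}$ be the bounded linear map $(u_0,f)\mapsto u(n)$ defined by \eqref{main eqn}. Denote by $F_{n,l}$ the set of smooth $\nu$ for which there exist $u_0$ and $f$ with
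$$
\|u_0\|+\|f\|_{\bL_2(n)}\le n,\qquad(u_0,\varphi_l)=1,\qquad S_{\nu,n}(u_0,f)=0 .
$$
The difference of the solutions corresponding to $\nu'$ and $\nu$ solves the equation with coefficient $\nu'$, zero initial value and the forcing $(\nu'-\nu)u\,dW_t$. By the energy estimate, $S_{\nu',n}\to S_{\nu,n}$ in operator norm as $\sup_\cO|\nu'-\nu|\to0$. Passing to weakly convergent subsequences of the pairs $(u_0,f)$, we see that $F_{n,l}$ is closed.

By (i), $F_{n,l}$ contains no function of the form \eqref{lacunary}. These functions are dense in $C^\infty$, because trigonometric polynomials are dense and the series tends to zero in $C^\infty$ as $j_0\to\infty$. Hence $\bigcup_{n,l}F_{n,l}$ is meagre.

Suppose finally that some $u_0$ which does not vanish a.e.\ in $\cO\setminus\overline G$ is steered to zero at some time. Extending the control by zero and multiplying $(u_0,f)$ by a constant, we find that $\nu\in F_{n,l}$ for some $n$ and $l$. So the complement of the union has the required property.
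\end{proof}

\section{Proof of Theorem \ref{torus thm}}

In this section $\cO=\bT^d$, with Lebesgue measure normalized to one. We write $h_n$ for the Fourier coefficients of $h$, and put
$$
\|h\|_{\pm M}^2=\sum_{n\in\bZ^d}e^{\pm2M(|n|)}|h_n|^2 .
$$

\begin{lemma}\label{smooth lem}
Let $\nu\in\cA_M$, let $p$ solve \eqref{backward}, and let $0\le t<t'\le T$ with $\tau:=t'-t\le1$. Then
$$
\bE\|p(t)\|_M^2\le e^{N/\tau}\,\bE\|p(t')\|^2,\qquad N=N(M,\nu).
$$
\end{lemma}

\begin{proof}
Let $u$ solve \eqref{main eqn} on $[t,t']$ with $f=0$ and $u(t)=h\in L_2(\Omega,\cF_t;L_2(\bT^d))$. Put $c_n(r)=\exp(-(t'-r)M(|n|)/\tau)$. By It\^o's formula,
$$
\frac d{dr}\big(c_n^2\,\bE|u_n|^2\big)=2\Big(\frac{M(|n|)}\tau-|n|^2\Big)c_n^2\,\bE|u_n|^2+c_n^2\,\bE|(\nu u)_n|^2 .
$$
Since $M(|n|)\le M(1)|n|$, we have $M(|n|)/\tau-|n|^2\le M(1)^2/(4\tau^2)$. Subadditivity gives $c_n\le e^{M(|n-l|)}c_l$. So, by Young's convolution inequality,
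$$
\sum_nc_n^2|(\nu u)_n|^2\le|\nu|_M^2\sum_nc_n^2|u_n|^2 .
$$
We integrate in $r$, sum over $n$, and apply Gronwall's inequality. This gives $\bE\|u(t')\|^2\le e^{N/\tau}\bE\|h\|_{-M}^2$. By \eqref{duality},
$$
|\bE(h,p(t))|^2\le e^{N/\tau}\,\bE\|h\|^2_{-M}\;\bE\|p(t')\|^2 .
$$
Now take $h_n=1_{|n|\le K}e^{2M(|n|)}p_n(t)$ and let $K\to\infty$.
\end{proof}

We also need two known results.

(a) \emph{Levinson's theorem} \cite[Chapter VII]{Ko}. Let $\lambda$ be a finite complex measure on $\fR$ with $|\lambda|(\fR\setminus(-r,r))\le Ne^{-M(r)}$ for all $r>0$, where $M$ is nondecreasing and $\int_1^\infty M(r)r^{-2}dr=\infty$. If the Fourier transform of $\lambda$ vanishes on an interval, then $\lambda=0$.

(b) \emph{Propagation of smallness} \cite{Ve,AEWZ}. Let $h$ satisfy $|D^\alpha h|\le H|\alpha|!\,r_0^{-|\alpha|}$ in $B_{2R}(0)$ for all $\alpha$, and let $E\subset B_R(0)$ have positive measure. Then
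$$
\sup_{B_R(0)}|h|\le N\|h\|_{L_1(E)}^\beta H^{1-\beta},
$$
where $N$ and $\beta\in(0,1)$ depend only on $d$, $R$, $r_0$ and $|E|$.

\begin{proof}[Proof of Theorem \ref{torus thm}]
{\bf Step 1.} We prove (i). If $M$ is not quasi-analytic, the function \eqref{lacunary} belongs to $\cA_M$, and Theorem \ref{one thm}(i) applies.

Let $M$ be quasi-analytic. We claim that a function $h$ with $\|h\|_M<\infty$ which vanishes in $G$ is zero. After mollifying, we may assume that $\sum e^{M(|n|)}|h_n|<\infty$ and that $h$ vanishes near a point $x_0$. For a unit vector $\mathbf e$, the function $r\mapsto h(x_0+r\mathbf e)$ is the Fourier transform of the measure with masses $h_ne^{in\cdot x_0}$ at the points $-n\cdot\mathbf e$. This measure satisfies the hypothesis of (a). So $h$ vanishes on every line through $x_0$, and the claim follows.

Now let $\nu\in\cA_M$, and let $p_T$ be orthogonal to all states reachable from $0$. By \eqref{duality}, $p(t)=0$ in $G$ for all $t$. Lemma \ref{smooth lem} and the claim, applied for each $\omega$, show that $p(t)=0$ for all $t<T$ close to $T$. Hence $p_T=0$, which proves approximate controllability.

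{\bf Step 2.} We prove (ii). Since a control can be extended by zero, we may assume that $T\le1$. An analytic $\nu$ belongs to $\cA_M$ with $M(r)=2r_0r$ for some $r_0>0$. For this gauge,
$$
\sup|D^\alpha h|\le N|\alpha|!\,r_0^{-|\alpha|}\|h\|_M .
$$
Applying (b) in a ball which contains a period cell, we get
\begin{equation}\label{interp}
\|h\|\le N\|h\|_{L_2(G)}^\beta\|h\|_M^{1-\beta}.
\end{equation}

For a solution of \eqref{backward} put
$$
a(t)=\big(\bE\|p(t)\|^2\big)^{1/2},\qquad a_G(t)=\big(\bE\|p(t)\|^2_{L_2(G)}\big)^{1/2}.
$$
Let $0\le t<t'\le T$, $\tau=t'-t$ and $r\in(t,t+\tau/2)$. By \eqref{free energy} and \eqref{duality}, $a(t)\le Na(r)$. We apply \eqref{interp} to $p(r)$ for each $\omega$, and then use H\"older's inequality, Lemma \ref{smooth lem} and Young's inequality. This gives
$$
a(t)\le e^{N/\tau}a_G(r)^\beta a(t')^{1-\beta}\le e^{-1/\tau}a(t')+e^{N'/\tau}a_G(r).
$$
Averaging over $r$, we find $L=L(\nu,G)>0$ such that
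\begin{equation}\label{telescope}
e^{-L/\tau}a(t)-e^{-(L+1)/\tau}a(t')\le\int_t^{t'}a_G(r)\,dr .
\end{equation}
Put
$$
t_0=0,\qquad t_{j+1}=t_j+\tau_j,\qquad\tau_j=\frac T{L+1}\Big(\frac L{L+1}\Big)^j .
$$
Then $t_j\uparrow T$ and $(L+1)/\tau_j=L/\tau_{j+1}$. Since $a$ is bounded, summing \eqref{telescope} over the intervals $(t_j,t_{j+1})$ yields
$$
a(0)\le e^{L(L+1)/T}\int_0^Ta_G(r)\,dr\le e^{L(L+1)/T}\|1_Gp\|_{\bL_2(T)} .
$$

Given $u_0$, the map $1_Gp\mapsto-\bE(u_0,p(0))$ is therefore a well-defined bounded linear functional on a subspace of $\bL_2(T)$. Let $f\in\bL_2(T)$ represent it. For this control, \eqref{duality} gives $\bE(u(T),p_T)=0$ for every $p_T$, and so $u(T)=0$.
\end{proof}

\end{document}
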